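# Every clusterable isotropic Gaussian mixture can be clustered in polynomial time

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider a mixture of $k$ identity-covariance Gaussians in $\mathbb R^d$, with no assumption on the means or weights. Suppose that the classifier that knows all the parameters has accuracy $\mathrm{acc}^*$. We give an unsupervised algorithm with accuracy at least $(\mathrm{acc}^*)^3-\varepsilon$ that runs in time $\mathrm{poly}(d,k,1/\varepsilon)$. This answers a question of Liu and Li.

If the means are $c\sqrt{\log k}$ apart for any fixed $c>0$, and the weights are at least inverse polynomial, we recover the parameters and reach accuracy $\mathrm{acc}^*-\varepsilon$ in polynomial time. In contrast, fitting an identity-covariance mixture to samples from one is NP-hard in general, even if extra components are allowed.

The algorithms rest on a dimension-free stability inequality for Gaussian deconvolution. As an application, we find the dependence on the number of clusters in transfer clustering.

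## 1. Introduction

Let $X=\mu_z+G$, where $\Pr(z=i)=w_i>0$ for $i\in[k]$ and $G\sim N(0,I_d)$ is independent of $z$. Write $\phi_s$ for the density of $N(0,s^2I_d)$, and set
$$\phi=\phi_1,\qquad \pi=\sum_i w_i\delta_{\mu_i},\qquad p_i=\phi(\cdot-\mu_i),\qquad p=\pi*\phi .$$
We observe independent copies of $X$. The accuracy of a clustering rule $u:\mathbb R^d\to\mathbb N$ is
$$\mathrm{acc}(u)=\max_{\sigma:[k]\to\mathbb N\text{ injective}}\Pr\big(u(X)=\sigma(z)\big).$$
Its largest possible value is $\mathrm{acc}^*=\int\max_i w_ip_i$, attained by the Bayes classifier.

Chakraborty and Nandy [CN] study when a related source dataset helps to cluster such a mixture. They project the target data onto a subspace learned from the source, and then cluster. They need an effective separation much larger than $k^3\sqrt{\log k}$, and they leave the true dependence on $k$ open. Behind their problem is a basic question, posed by Liu and Li [LL]:

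> Can we cluster any clusterable mixture of isotropic Gaussians in polynomial time?

### Previous results

Let $\Delta=\min_{i\ne l}|\mu_i-\mu_l|$, and take equal weights for simplicity.

- Vempala and Wang [VW] cluster in polynomial time at separation about $k^{1/4}$.
- The algorithms of [HL, KSS, DKS] handle $\Delta\ge k^{c}$ in polynomial time. They handle $\Delta\ge C\sqrt{\log k}$ in quasi-polynomial time.
- Liu and Li [LL] reach $\Delta\ge(\log k)^{1/2+c}$ in polynomial time.
- Diakonikolas and Kane [DK2] reach $\Delta\ge C\sqrt{\log k}$ for a large constant $C$, when all pairwise distances are comparable. They expect that the last condition can be removed.
- Regev and Vijayaraghavan [RV] show that estimating the means can require superpolynomially many samples when $\Delta=o(\sqrt{\log k})$.

Without separation, Do and Dao [DD] recently gave a polynomial-time algorithm that outputs a sampler close to $p$ in total variation. Their output is not a Gaussian mixture, and their guarantee does not concern labels. A Gaussian mixture close to $p$ can be found in quasi-polynomial time if extra components are allowed [DK1], and in polynomial time for fixed $k$ and bounded means [HC].

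Separation conditions do not capture clusterability. Means spaced $10$ apart on a line can be clustered almost perfectly, for every $k$. So can the vertices of a $\log_2k$-dimensional cube of side $C\sqrt{\log\log k}$.

### New results

Throughout, $k\ge2$ and $0<\varepsilon<1/2$.

**Theorem 1 (clustering).** There is an algorithm that uses $\mathrm{poly}(d,k,1/\varepsilon)$ samples and time and, for every mixture, outputs a polynomial-time rule $\hat u$ with
$$\mathbb E\,\mathrm{acc}(\hat u)\ \ge\ (\mathrm{acc}^*)^3-\varepsilon .$$
In particular, its expected error is at most three times the Bayes error, plus $\varepsilon$.

The rule may use more than $k$ labels, and unmatched labels count as errors. Keeping only the $k$ largest clusters at most doubles the error, because a discarded matched cluster is no larger than a retained unmatched one.

Some loss against $\mathrm{acc}^*$ is unavoidable. For $\frac12N(0,1)+\frac12N(1,1)$, a nearly optimal rule must be close to the midpoint split. Now divide the first component into many identical components. The density is unchanged and $\mathrm{acc}^*\ge1/2$, but the midpoint split has accuracy about $0.35$. Under mild separation there is no loss.

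**Theorem 2 (separated mixtures).** Suppose $k$ is known, along with lower bounds $\Delta$ on the separation and $w$ on the weights. Using
$$\mathrm{poly}(d,k,1/w,1/\varepsilon)\cdot\exp\big(O(\log^2k/\Delta^2)\big)$$
samples and time, one can, with probability $1-\varepsilon$, estimate all means and weights within $\varepsilon$ and output a rule with accuracy at least $\mathrm{acc}^*-\varepsilon$.

This is polynomial at $\Delta=c\sqrt{\log k}$ for **every** fixed $c>0$, which exactly complements [RV]. It is quasi-polynomial at constant separation.

Theorem 1 follows from an algorithm that removes any fixed fraction of the noise.

**Theorem 3 (deconvolution).** Fix $s\in(0,1]$. From samples of an arbitrary mixture $\pi*\phi$, one can compute in time $(dk/\varepsilon)^{C(s)}$ a polynomial-time evaluable function $\hat p_s\ge0$ such that $\|\hat p_s-\pi*\phi_s\|_1\le\varepsilon$ with probability $1-\varepsilon$.

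The case $s=1$, with a sampler as output, is the theorem of [DD]. The case $s<1$ is new.

The usual way to cluster is to fit a mixture and use its Bayes classifier. The fitting step is intractable.

**Theorem 4 (fitting is hard).** Suppose a $\mathrm{poly}(d,k,1/\varepsilon)$-time algorithm, given samples from any $k$-component mixture with means in the unit ball, outputs with probability $2/3$ a mixture $\sum_j\hat w_jN(\hat\mu_j,I_d)$ within total variation distance $\varepsilon$. The output may have any number of components. Then $\mathsf{NP}=\mathsf{RP}$.

Maximum likelihood was known to be NP-hard on worst-case datasets [TD]. In Theorem 4 the data come from the model itself.

Section 9 returns to [CN]. With a polynomial target sample size, we replace their $k^3\sqrt{\log k}$ by $\sqrt{\log k}$. We also prove that this order is necessary when the target alone is too weak.

The exponents of our polynomials are large, and we make no claim of practicality.

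### Borrowed ideas

Iterated low-rank projection and pair tests on differences come from [LL] and [DK2]. Covering the means and splitting an observation into independent views are also used in [DD]. The splitting device is known as data fission [LDWR]. Section 5 uses a regularized form of the flat extension of moment matrices [CF]. Section 6 uses correlated rounding [KT], in its exponential-clock form. Section 7 ends with the multi-view spectral method [AHK]. The encoding in Section 8 is inspired by private circuits [ISW] and Tseitin's parity formulas.

## 2. Conventions

Our algorithms count samples and real arithmetic operations, including elementary functions, eigendecompositions and Gaussian draws. Theorem 4 concerns randomized Turing machines that read samples to polynomially many bits. Each step of an algorithm uses fresh samples. The letters $c,C$ denote absolute constants, and $|\cdot|$ is the Euclidean or Frobenius norm.

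**Views.** Draw independent standard Gaussians $G_1,\dots,G_m$ with average $\bar G$. Given $z$, the *views*
$$Y_j=X/\sqrt m+G_j-\bar G$$
are independent $N(\mu_z/\sqrt m,I)$, as their covariances show. For $0\le\tau\le1$, the *contraction* $\tau X+\sqrt{1-\tau^2}\,G_1$ has conditional law $N(\tau\mu_z,I)$. We also use the identity
$$\phi(x-\mu)\phi(y-\mu)=\phi_{1/\sqrt2}\Big(\frac{x+y}2-\mu\Big)\,\phi_{\sqrt2}(x-y).\tag{1}$$

**Hermite expansions.** Let $\gamma=N(0,I_d)$, with orthonormal Hermite basis $h_\alpha$. Put
$$L_\mu(x)=e^{\langle\mu,x\rangle-|\mu|^2/2}=\sum_\alpha\frac{\mu^\alpha}{\sqrt{\alpha!}}h_\alpha(x).$$
Then $\|L_\mu\|_{L^r(\gamma)}=e^{(r-1)|\mu|^2/2}$. Let $f^{[n]}$ be the part of $f$ of Hermite degree $n$. Gaussian hypercontractivity [O, Chapter 11] gives
$$\sum_n5^{-n}\|f^{[n]}\|_{L^2(\gamma)}^2\le\|f\|^2_{L^{6/5}(\gamma)},\qquad \|f^{[n]}\|_{L^4(\gamma)}^2\le3^n\|f^{[n]}\|_{L^2(\gamma)}^2.\tag{2}$$

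## 3. A dimension-free stability inequality

**Proposition 5.** Let $a=\sum_{i\le k}a_i\delta_{\mu_i}$ be a signed measure on $\mathbb R^d$ with $\sum|a_i|\le1$. For $0<s\le1$,
$$\|a*\phi_s\|_1\le2k\,\|a*\phi\|_1^{\,s^2/2560}.$$

*Proof.* Let $\delta=\|a*\phi\|_1\le1$. If $\delta=0$ then $a=0$, so assume $\delta>0$.

*Step 1.* We show that
$$\Big|\sum_la_le^{-|\mu_l|^2/40}\Big|\le3k\delta^{1/80}.\tag{3}$$
Put $\nu_l=\mu_l/\sqrt2$ and $R^2=\log(1/\delta)$. Define
$$\mathcal K=\{y:\langle y,\nu_l\rangle\le R|\nu_l|\text{ for all }l\},\qquad\chi_l=\Pr(\nu_l+G\in\mathcal K).$$
Gaussian tail bounds give
$$\chi_l\le e^{-(|\nu_l|-R)_+^2/2}\le e^{R^2/2-|\nu_l|^2/4},\qquad 1-\chi_l\le ke^{-R^2/8}\ \text{ if }|\nu_l|\le R/2 .$$

Let $b_l=a_l\chi_l$ and $h=\sum b_lL_{\nu_l}$. The signed measure $h\,d\gamma$ arises from $a*\phi$ by splitting into two views, restricting the first to $\mathcal K$, and keeping the second. Hence $\|h\|_{L^1(\gamma)}\le\delta$. The bound on $\chi_l$ gives $\|h\|_{L^{3/2}(\gamma)}\le e^{R^2/2}=\delta^{-1/2}$. By Hölder's inequality,
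$$\|h\|^2_{L^{6/5}(\gamma)}\le\|h\|_{L^1(\gamma)}\|h\|_{L^{3/2}(\gamma)}\le\delta^{1/2}.$$

Let $B_n=\sum b_l\nu_l^{\otimes n}$, so that $\|h^{[n]}\|^2_{L^2(\gamma)}=|B_n|^2/n!$. By (2),
$$|B_{2n}|\le5^n\sqrt{(2n)!}\,\delta^{1/4}\le10^nn!\,\delta^{1/4}.$$
As a $d^n\times d^n$ matrix, $B_{2n}$ has rank at most $k$. Its trace therefore satisfies
$$\Big|\sum_lb_l|\nu_l|^{2n}\Big|\le\sqrt k\,10^nn!\,\delta^{1/4}.$$
Summing the exponential series gives $|\sum b_le^{-|\nu_l|^2/20}|\le2\sqrt k\,\delta^{1/4}$.

Finally, $(1-\chi_l)e^{-|\nu_l|^2/20}\le k\delta^{1/80}$, both when $|\nu_l|\le R/2$ and when $|\nu_l|>R/2$. This proves (3).

*Step 2.* Consider the entire function
$$g(\lambda)=\sum_{i,l}a_ia_le^{-\lambda|\mu_i-\mu_l|^2}.$$
Translation and contraction do not increase $\delta$. So (3) also holds with each $\mu_l$ replaced by $\tau(\mu_l-\mu_i)$, for $0\le\tau\le1$. Thus $|g|\le m:=\min(1,3k\delta^{1/80})$ on $[0,\lambda_0]$, where $\lambda_0=1/40$. Also $|g|\le1$ on the right half-plane.

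The map $\lambda\mapsto\sqrt{\lambda^2-\lambda_0^2}$ sends the right half-plane, slit along $[0,\lambda_0]$, onto the right half-plane. It sends the slit to $[-i\lambda_0,i\lambda_0]$. Seen from a real point $\lambda>\lambda_0$, the slit therefore has harmonic measure $\omega=\frac2\pi\arcsin(\lambda_0/\lambda)$. The two-constants theorem (the maximum principle for $\log|g|$) gives $|g(\lambda)|\le m^\omega$. At $\lambda=1/(4s^2)$ we have $\omega\ge s^2/16$, so
$$g(1/(4s^2))\le(3k)^{1/16}\delta^{s^2/1280}.$$

*Step 3.* Let $\psi_i=\sqrt{\phi_s(\cdot-\mu_i)}$. In $L^2(dx)$ we have $\langle\psi_i,\psi_l\rangle=e^{-|\mu_i-\mu_l|^2/(8s^2)}$. So the operator $\sum a_i\psi_i\otimes\psi_i$ has rank at most $k$ and squared Hilbert–Schmidt norm $g(1/(4s^2))$.

Let $\lambda_j$ be its nonzero eigenvalues and $e_j$ its unit eigenfunctions. Then $a*\phi_s=\sum a_i\psi_i^2=\sum\lambda_je_j^2$. Hence
$$\|a*\phi_s\|_1\le\sum_j|\lambda_j|\le\sqrt{k\,g(1/(4s^2))}\le2k\delta^{s^2/2560}.\qquad\square$$

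## 4. Bounded features that represent the components

We next learn a small linear space that nearly contains every $p_i$ of non-negligible weight. It is essential that its dimension, and the size of its features, depend only logarithmically on the accuracy.

### 4.1 Components near the origin

**Lemma 6.** Let $R\ge1$, $0<\eta<1/2$ and $t=\lceil R^2+2\log_2(2/\eta)\rceil$. In time $\mathrm{poly}(d,k,e^{R^2},1/\eta)$ one can compute a vector $f$ of at most $k(t+1)$ orthonormal functions in $L^2(\gamma)$ with these properties.

- The functions include the constant $1$. Each has a single Hermite degree, at most $t$, and can be evaluated in polynomial time.
- With probability $1-\eta$, every $i$ with $w_i\ge\eta$ and $|\mu_i|\le R$ satisfies $\mathrm{dist}(\sqrt{L_{\mu_i}},\mathrm{span}f)\le\eta$.

Nothing is assumed about the other components.

*Proof.* Use two views $Y,Y'$, with means $\nu_i=\mu_i/\sqrt2$. For $j\le d$ and $n\le t$ we build a space $V^{j,n}$ of dimension at most $k$. It consists of functions of $x_1,\dots,x_j$ of Hermite degree $n$. Let $V^{0,0}$ be the constants, and let $V^{0,n}=0$ for $n>0$.

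Given the spaces for $j-1$, let $\varphi$ be an orthonormal basis of
$$W^{j,n}=\bigoplus_{l=0}^nV^{j-1,n-l}\,h_l(x_j).$$
It has at most $k(t+1)$ entries. Put $\bar\varphi=\varphi\,\mathbf 1\{|\varphi|\le B\}$, with $B$ chosen below. Let $u_i=\mathbb E[\varphi(Y)\mid z=i]$ and $\bar u_i=\mathbb E[\bar\varphi(Y)\mid z=i]$. The matrix
$$\Lambda=\mathbb E\,\bar\varphi(Y)\bar\varphi(Y')^\top=\sum_iw_i\bar u_i\bar u_i^\top$$
is positive semidefinite of rank at most $k$, despite the truncation.

Estimate $\Lambda$ within $\kappa$ in operator norm by a symmetrized sample average. Let $\Pi$ project onto the top $k$ eigenvectors of the estimate, or onto everything if the dimension is at most $k$. Let $V^{j,n}\subseteq W^{j,n}$ be the corresponding subspace. The bases can be evaluated by dynamic programming over $(j,n)$. Output a basis of $\bigoplus_{n\le t}V^{d,n}$.

Fix $i$ with $w_i\ge\eta$ and $|\mu_i|\le R$, and write $\nu=\nu_i$ with coordinates $\nu(j)$. By Weyl's inequality, $\|(I-\Pi)\Lambda(I-\Pi)\|\le2\kappa$. So $|(I-\Pi)\bar u_i|^2\le2\kappa/\eta$. By Cauchy–Schwarz and (2),
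$$|u_i-\bar u_i|\le B^{-1}\int|\varphi|^2L_\nu\,d\gamma\le k(t+1)3^te^{R^2/4}/B .$$
Hence, for any $\zeta>0$, we can ensure $|(I-\Pi)u_i|\le\zeta$ at every step, with total failure probability $\eta$. The cost is polynomial in $1/\zeta$ and the stated parameters.

Let $L^{j,n}$ be the part of the expansion of $L_\nu$ that has degree $n$ and involves only $x_1,\dots,x_j$. Let $e_{j,n}=\mathrm{dist}(L^{j,n},V^{j,n})$. The projection of $L^{j,n}$ onto $W^{j,n}$ has coordinates $u_i$. By Pythagoras,
$$e_{j,n}^2\le\zeta^2+\sum_{l\le n}\frac{\nu(j)^{2l}}{l!}\,e_{j-1,n-l}^2\le\zeta^2+e^{\nu(j)^2}\max_me_{j-1,m}^2 .$$
Thus $e_{d,n}^2\le de^{R^2/2}\zeta^2$.

Now $\sqrt{L_{\mu_i}}=e^{-|\mu_i|^2/8}\sum_n2^{-n/2}L^{d,n}$. The terms with $n>t$ have total squared norm
$$e^{-|\mu_i|^2/4}\sum_{n>t}\frac{(|\mu_i|^2/4)^n}{n!}\le2^{-t}e^{R^2/4}\le\eta^2/4 .$$
It remains to choose $\zeta$ with $(t+1)de^{R^2/2}\zeta^2=\eta^2/4$. $\square$

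### 4.2 Covering the means

**Lemma 7.** In time $\mathrm{poly}(d,k,1/\eta)$ one can compute at most $k$ centres such that, with probability $1-\eta$, every $\mu_i$ with $w_i\ge\eta$ is within $C\sqrt{\log(dk/\eta)}$ of a centre.

*Proof.* *A pair test.* Let $\theta<1/4$ be chosen below, and put
$$\rho=\sqrt d+\sqrt{2\log(1/\theta)},\qquad J=\lfloor\log_2(2\rho)\rfloor,\qquad R=C_1\sqrt{\log(dk/\theta)} .$$
For independent samples $X,X'$, the vector $Z=(X-X')/\sqrt2$ is a $k^2$-component mixture with mean $\nu=(\mu_z-\mu_{z'})/\sqrt2$. Let $Z_j$ be its contraction by $2^{-j}$, for $0\le j\le J$.

Apply Lemma 6 to each $Z_j$, with radius $2R$ and parameter $\theta/k^2$. This gives systems $f_j$ of size at most $D_1=O(k^2R^2)$. All calls succeed except with probability $(J+1)\theta$, and we condition on success. *Accept* the pair if
$$|Z|\le\rho\quad\text{and}\quad|f_j(Z_j)|^2\le H:=(J+1)D_1/\theta\ \text{ for all }j .$$
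We claim that
$$\Pr(\text{reject},\ z=z')\le2\theta,\qquad\Pr(\text{accept},\ |\nu|>R)\le3\theta.\tag{4}$$

The first bound follows from Gaussian concentration and Markov's inequality, since $\int|f_j|^2d\gamma\le D_1$.

For the second, the label pairs of weight below $\theta/k^2$ contribute at most $\theta$. A pair with $|\nu|>2\rho$ is accepted with probability at most $\theta$. For any remaining pair with $|\nu|>R$, choose $j$ so that $v=2^{-j}\nu$ has $R<|v|\le2R$.

Let $g$ be the projection of $\sqrt{L_v}$ onto $\mathrm{span}f_j$. It has norm at most $1$, so $g^2\le|f_j|^2$ pointwise. Under $N(v,I)$,
$$\mathbb E\big(g/\sqrt{L_v}-1\big)^2\le\theta^2,\qquad\mathbb E\,L_v^{-1/2}=e^{-|v|^2/8}.$$
Acceptance forces $g^2\le L_v/4$ or $L_v\le4H$. Its probability is therefore at most $4\theta^2+2\sqrt He^{-R^2/8}$. This is at most $2\theta$ if $C_1$ is large, which proves (4).

*A centre for one sample.* Fix $\kappa>0$ and put $\beta=\kappa/k$. Consider three conditions on $(X,z)$:

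1. $w_z\ge2\beta$.
2. $\Pr(\text{reject},z'=z\mid X,z)\le\beta$.
3. $\mathbb E[\,|\nu|\mathbf 1\{\text{accept},|\nu|>R\}\mid X,z]\le\beta$.

They fail with probabilities at most $2\kappa$, $2\theta/\beta$ and $\sqrt{3\theta}(\rho+\sqrt d)/\beta$. The last bound uses Cauchy–Schwarz and the fact that $|\nu|\le\rho+|Z-\nu|$ on acceptance. For $\theta=(\kappa/dk)^C$, the total is at most $4\kappa$.

Under the three conditions, a fresh $X'$ is accepted with probability at least $\beta$. Conditioning a standard Gaussian vector on such an event moves its mean by at most $\sqrt{2\log(1/\beta)}$, by Jensen's inequality applied to its moment generating function. Hence
$$\big|\mathbb E[X'\mid X,\text{accept}]-\mu_z\big|\le\sqrt2(R+1)+\sqrt{2\log(1/\beta)} .$$
Accepted points lie within $\sqrt2\rho$ of $X$. So an average $c(X)$ of polynomially many accepted points estimates this conditional mean within $1$, except with probability $\kappa$. Altogether, with probability $1-5\kappa$,
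$$|c(X)-\mu_z|\le R'=O\big(\sqrt{\log(dk/\kappa)}\big).$$

*The cover.* Compute $c(X)$ for $N=\lceil\eta^{-1}\log(3k/\eta)\rceil$ samples, with $\kappa=\eta/(15N)$. With probability $1-\eta$, every component of weight at least $\eta$ is sampled and every $c(X)$ is within $R'$ of its mean. Keep a maximal subset with pairwise distances above $2R'$. It has at most $k$ points and covers the required means within $3R'$. $\square$

### 4.3 The features

**Proposition 8.** In time $\mathrm{poly}(d,k,1/\eta)$ one can compute a number $D\le Ck^2\log(dk/\eta)$, a probability density $q>0$, and a map $F$ with at most $D^2$ coordinates, with these properties.

- $|F|\le D$ everywhere, and $F$ and $q$ can be evaluated in polynomial time.
- $q$ can be sampled to any inverse-polynomial accuracy in polynomial time.
- With probability $1-\eta$, there are vectors $A_i$ with $|A_i|\le1$ such that the errors $e_i=\|p_i-\langle A_i,F\rangle q\|_1$ satisfy $e_i\le1$ and $\sum w_ie_i\le\eta$.

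*Proof.* Let $\eta'=\eta/(4k)$. Lemma 7 with parameter $\eta'$ gives centres $c_j$. Apply Lemma 6 to each $X-c_j$, with the covering radius and parameter $\eta'$, to get systems $f_j$. Let $D$ be their total size. Put $\Psi_j(x)=\sqrt{\phi(x-c_j)}\,f_j(x-c_j)$, and define
$$q=\frac1D\sum_j|\Psi_j|^2,\qquad F=\frac1q\bigoplus_j\Psi_j\Psi_j^\top .$$
Then $|F|\le D$.

The density $q$ is a uniform mixture of translates of measures $g^2d\gamma$, and $\int g^4d\gamma\le9^t$ by (2). Truncating $g^2$ at height $B$ loses mass at most $9^t/B$. So rejection sampling from $\gamma$ gives the sampler.

If $w_i\ge\eta'$, then for some $j$ the projection $\langle b,\Psi_j\rangle$ of $\sqrt{p_i}$ is within $\eta'$ of $\sqrt{p_i}$ in $L^2(dx)$. Here $|b|\le1$. Take $A_i=bb^\top$ in block $j$. Cauchy–Schwarz gives $e_i\le2\eta'$. For the other components take $A_i=0$. Then $\sum w_ie_i\le(k+2)\eta'\le\eta$. $\square$

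**Reconstruction from moments.** Define
$$m_i=\int Fp_i,\qquad T_n=\sum_iw_im_i^{\otimes n},\qquad\Sigma=\int FF^\top q .$$
Let $M$ be the matrix with columns $\sqrt{w_i}\,m_i$. For $0<\theta\le1$, define the linear map
$$S_\theta m=\big\langle(\Sigma+\theta^2I)^{-1}m,F\big\rangle\,q .$$

The Hilbert norm $(\int h^2/q)^{1/2}$ dominates $\|h\|_1$. For $h=\langle v,F\rangle q$ it equals $|\Sigma^{1/2}v|$. So $S_\theta$ has norm at most $1/\theta$ into this Hilbert space. Taking tensor powers gives
$$\|S_\theta^{\otimes n}T\|_1\le\theta^{-n}|T|.\tag{5}$$

We have $|m_i-\Sigma A_i|\le De_i$ and
$$S_\theta m_i-\langle A_i,F\rangle q=S_\theta(m_i-\Sigma A_i-\theta^2A_i).$$
Thus $\epsilon_i:=\|S_\theta m_i-p_i\|_1\le\theta+2De_i/\theta$. Call $\theta$ *admissible* if $\sqrt{2D}\,\eta^{1/8}\le\theta\le1$. For admissible $\theta$ we get $(\sum w_i\epsilon_i^4)^{1/4}\le2\theta$.

This has two consequences. For $n\le4$, by Minkowski's inequality,
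$$\Big\|S_\theta^{\otimes n}T_n-\sum_iw_ip_i^{\otimes n}\Big\|_1\le\sum_iw_i\big((1+\epsilon_i)^n-1\big)\le(1+2\theta)^n-1.\tag{6}$$
For every unit vector $v\in\mathbb R^k$, by (5) and Cauchy–Schwarz,
$$\Big\|\sum_i\sqrt{w_i}\,v_ip_i\Big\|_1\le|Mv|/\theta+2\theta.\tag{7}$$

## 5. Deconvolution: proof of Theorem 3

The idea is to split each sample into three views and then synthesize a fourth.

In this section, $p_i$ denotes the density of one of three views, $N(\mu_i/\sqrt3,I)$. Apply Proposition 8 to the mixture of these densities. The tensors
$$T_2=\mathbb E\,F(Y_1)\otimes F(Y_2),\qquad T_3=\mathbb E\,F(Y_1)\otimes F(Y_2)\otimes F(Y_3)$$
can be estimated from samples. We show that they determine $T_4$ stably.

Let $U$ have columns $\sqrt{w_i}\,m_i\otimes m_i$. As matrices, $T_2=MM^\top$, $T_3=UM^\top$ and $T_4=UU^\top$. Define
$$\tilde T_4=T_3(T_2+\lambda^2I)^{-1}T_3^\top .$$

**Claim.** If $\lambda^{1/4}$ is admissible, then $|T_4-\tilde T_4|\le Ck^3D^4\lambda^c$.

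Let $v_1,\dots,v_k$ be orthonormal eigenvectors of $M^\top M$. Then
$$T_4-\tilde T_4=\lambda^2U(M^\top M+\lambda^2I)^{-1}U^\top=\sum_j\frac{\lambda^2}{|Mv_j|^2+\lambda^2}\,(Uv_j)(Uv_j)^\top .$$
Fix one eigenvector $v$ and put $a_i=\sqrt{w_i}\,v(i)$. Then $\sum|a_i|\le1$, so $|Uv|\le D^2$.

If $|Mv|^2\ge\lambda$, the corresponding term has norm at most $\lambda D^4$.

Otherwise, (7) with $\theta=\lambda^{1/4}$ gives $\|\sum a_ip_i\|_1\le3\lambda^{1/4}$. By (1) and Proposition 5 with $s^2=1/2$,
$$|Uv|\le D^2\Big\|\sum_ia_i\,p_i\otimes p_i\Big\|_1\le2kD^2(3\lambda^{1/4})^{1/5120}.$$
Summing the $k$ terms proves the claim.

**One step of noise reduction.** Given $\theta<1/2$, take $\eta=(\theta/dk)^C$ and $\lambda=\eta^{1/4}$. Recall that $D$ is only logarithmic in $1/\eta$. So for large $C$, both $\theta$ and $\lambda^{1/4}$ are admissible, and $|T_4-\tilde T_4|\le\theta^5$. By (5) and (6),
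$$\Big\|S_\theta^{\otimes4}\tilde T_4-\sum_iw_ip_i^{\otimes4}\Big\|_1=O(\theta).$$

The quantities $\Sigma,T_2,T_3$ are expectations of variables bounded by $D^3$. The matrices we invert have eigenvalues at least $\min(\theta^2,\lambda^2)$. We may therefore replace $\Sigma,T_2,T_3$ by averages of polynomially many samples. This costs a further $O(\theta)$ in error and in failure probability.

The resulting function $\hat h$ is bounded by a known polynomial factor times $q^{\otimes4}$. Rejection sampling draws $(Y_1,\dots,Y_4)$ from the density proportional to $\hat h_+$. Then $(Y_1+\dots+Y_4)/2$ is within $O(\theta)$, in total variation, of
$$\sum_iw_iN\big(\sqrt{4/3}\,\mu_i,\ I\big).$$

**Iteration.** Repeat this step $r$ times, where $(4/3)^{r/2}\ge1/s$, and contract the means to exactly $\mu_i/s$. Apply Proposition 8 to this last mixture. By (6) with $n=1$, the positive part of the empirical version of $S_\theta T_1$ estimates its density. Rescaling by $s$ gives $\hat p_s$.

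Choose the accuracies backwards. If a stage uses $N$ samples, run the preceding stage with error and failure probability at most $c\varepsilon/((r+1)N)$. Its synthetic samples can then be coupled with exact ones. Since $r$ depends only on $s$, the total cost is $(dk/\varepsilon)^{C(s)}$. $\square$

## 6. Clustering: proof of Theorem 1

Return to $p_i=\phi(\cdot-\mu_i)$. Let
$$Q(x,y)=\sum_iw_ip_i(x)p_i(y)$$
be the joint density of two observations with the same label. By (1), $Q$ is determined by $\pi*\phi_{1/\sqrt2}$. Theorem 3 therefore gives evaluable functions $\hat Q,\hat p\ge0$ with
$$\|\hat Q-Q\|_1\le\eta,\qquad\|\hat p-p\|_1\le\eta,$$
except with probability $2\eta$. We condition on this event.

**The rule.** Draw fresh samples $Y_1,\dots,Y_N\sim p$ and independent standard exponentials $E_1,\dots,E_N$. Set
$$\hat u(x)=\arg\max_{n\le N}\ \frac{\hat Q(x,Y_n)}{\hat p(Y_n)\,E_n}.$$
A ratio with zero denominator is read as $0$.

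**Exponential clocks.** For a nonnegative vector $b$, write $u(b)=\arg\max_nb_n/E_n$. If $b_n,c_n>0$, then up to null events, $u(b)=u(c)=n$ exactly when $E_m>E_n\max(b_m/b_n,c_m/c_n)$ for all $m\ne n$. Hence
$$\Pr\big(u(b)=u(c)=n\big)=\frac1{\sum_m\max(b_m/b_n,\,c_m/c_n)}\ge\frac{\min(b_n,c_n)}{\sum_m\max(b_m,c_m)}.\tag{8}$$
The lower bound is trivial if $b_nc_n=0$.

**The matching.** Let $\Omega_1,\dots,\Omega_k$ be the regions of the Bayes classifier. Put
$$\ell_i=\frac{p_i}p\le\frac1{w_i},\qquad P_i=w_i\ell_i,\qquad r(x,y)=\frac{Q(x,y)}{p(x)p(y)}=\sum_iP_i(x)\ell_i(y).$$
Let $u_i=u\big((\ell_i(Y_n))_n\big)$. Set $\sigma(i)=u_i$ if $Y_{u_i}\in\Omega_i$, and $\sigma(i)=N+i$ otherwise. The regions are disjoint, so $\sigma$ is injective.

**The success probability.** Take a fresh pair $(X,z)$ and put
$$b_n=\frac{\hat Q(X,Y_n)}{p(X)\hat p(Y_n)},\qquad c_n=P_z(X)\ell_z(Y_n),\qquad r_n=r(X,Y_n).$$
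Then $u(b)=\hat u(X)$, $u(c)=u_z$ and $c_n\le r_n$. Define
$$\bar c=\frac1N\sum_nc_n\mathbf 1\{Y_n\in\Omega_z\},\qquad\bar r=\frac1N\sum_nr_n,\qquad\xi=\frac1N\sum_n|b_n-r_n| .$$
Sum (8) over those $n$ with $Y_n\in\Omega_z$. The probability over the clocks that $\hat u(X)=\sigma(z)$ is at least
$$\frac{(\bar c-\xi)_+}{\bar r+\xi}\ \ge\ \bar c-|\bar r-1|-2\min(1,\xi).\tag{9}$$
For $\xi\le1$, this inequality holds because the left side lies in $[0,1]$. For $\xi>1$, the right side is negative, because $\bar c\le\bar r$.

We now take the expectation of each term on the right of (9).

First, $\ell_i(Y_n)$ has mean $1$ and variance at most $1/w_i$. So
$$\mathbb E|\bar r-1|\le\sum_i\frac{w_i}{\sqrt{Nw_i}}\le\sqrt{k/N}.$$

Second, let $v_n=\hat p(Y_n)/p(Y_n)$. Then $\mathbb E|v_n-1|\le\eta$, so all $v_n\ge1/2$ except with probability $2N\eta$. On that event,
$$|b_n-r_n|\le\frac{2\,|\hat Q-Q|(X,Y_n)}{p(X)p(Y_n)}+2r_n|v_n-1| .$$
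The right side has mean at most $4\eta$, because $\mathbb E[r_n\mid Y_n]=1$. Thus $\mathbb E\min(1,\xi)\le(2N+4)\eta$.

Third, let $t_i=\int_{\Omega_i}w_ip_i$ and $\omega_i=\int_{\Omega_i}p$. Then $\sum t_i=\mathrm{acc}^*$ and $\sum\omega_i=1$. Omitting indices with $\omega_i=0$,
$$\mathbb E\,\bar c=\sum_i\Big(\int\frac{(w_ip_i)^2}p\Big)\frac{t_i}{w_i}\ \ge\ \sum_i\frac{t_i^3}{\omega_iw_i}\ \ge\ \Big(\sum_it_i\Big)^3 .$$
The first inequality is Cauchy–Schwarz on $\Omega_i$. The second is Hölder's inequality.

Altogether,
$$\mathbb E\,\mathrm{acc}(\hat u)\ge(\mathrm{acc}^*)^3-\sqrt{k/N}-(4N+10)\eta .$$
Take $N=\lceil4k/\varepsilon^2\rceil$ and $\eta=\varepsilon/(28N)$. $\square$

## 7. Separated mixtures: proof of Theorem 2

Use three views, and let $p_i$ be the density of $N(\nu_i,I)$ with $\nu_i=\mu_i/\sqrt3$.

**Conditioning.** Put $s^2=\min\{1,\Delta^2/(24\log 4k)\}$. The law $N(\nu_i,s^2I)$ gives mass at least $3/4$ to the Voronoi cell of $\nu_i$. Let $a=\sum a_i\delta_{\nu_i}$, and test against the function equal to $\mathrm{sign}(a_i)$ on cell $i$. This gives $\|a*\phi_s\|_1\ge\frac12\sum|a_i|$. By Proposition 5 and homogeneity,
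$$\Big\|\sum_ia_ip_i\Big\|_1\ge\zeta\sum_i|a_i|,\qquad\zeta=(4k)^{-2560/s^2}.$$
Apply Proposition 8 with $\eta=(\zeta w\varepsilon/dk)^C$, so that $\theta=\zeta\sqrt w/4$ is admissible. By (7), every unit vector $v$ satisfies
$$|Mv|\ge\sigma_0:=\zeta^2w/8 .$$

**Spectral step.** The matrix $T_2=MM^\top$ has rank $k$, and its nonzero eigenvalues are at least $\sigma_0^2$. Let $W$ be its inverse square root on its range. The vectors $o_i=\sqrt{w_i}\,Wm_i$ are orthonormal. For any bounded function $\psi$,
$$B(\psi):=\mathbb E\big[\psi(Y_3)\,WF(Y_1)F(Y_2)^\top W\big]=\sum_i\Big(\int\psi p_i\Big)o_io_i^\top .$$

Take $\psi=\langle g,F\rangle$ for a standard Gaussian vector $g$. The bound on $M$ gives $|m_i|\ge\sigma_0$ and $|m_i-m_l|\ge\sigma_0$ for $i\neq l$. So, except with probability $\varepsilon/4$, the eigenvalues $\langle g,m_i\rangle$ are at least $c\varepsilon\sigma_0/k^2$ from each other and from zero.

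The eigenvectors then give the $o_i$ up to sign. From them we get
$$w_i=\langle o_i,WT_1\rangle^2,\qquad\int\psi p_i=o_i^\top B(\psi)o_i\quad\text{for every bounded }\psi .$$
All gaps are inverse polynomial in $d,k,1/\sigma_0,1/\varepsilon$. By the Davis–Kahan theorem, sample averages give these quantities to any inverse-polynomial accuracy at polynomial cost, provided $\psi$ is polynomially bounded.

**The means.** Let $R$ be the covering radius from Lemma 7. Some centre $c_j$ has $p_i$-mass at least $3/4$ within distance $R+2\sqrt d$. Taking $\psi$ to be the indicators of these balls, we find a centre for which this mass is at least $1/2$. It satisfies $|c_j-\nu_i|\le R+4\sqrt d$.

Now use the coordinates of $\psi(y)=(y-c_j)\mathbf 1\{|y-c_j|\le H\}$. This estimates $\nu_i-c_j$ with bias at most $((R+4\sqrt d)^2+d)/H$, which is small for a polynomial $H$.

Finally, the classifier $\arg\max_i\hat w_i\phi(x-\hat\mu_i)$ loses at most
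$$2\sum_i\|\hat w_i\phi(\cdot-\hat\mu_i)-w_i\phi(\cdot-\mu_i)\|_1$$
against $\mathrm{acc}^*$. So parameter accuracy $c\varepsilon/k$ suffices. Since $1/\zeta\le\mathrm{poly}(k)\exp(O(\log^2k/\Delta^2))$, the cost is as claimed. $\square$

## 8. Fitting is hard: proof of Theorem 4

We reduce from the NP-complete problem of solving quadratic equations $\sum_{a,b}c_{ab}x_ax_b=c$ over $\mathbb F_2$. The means of the mixture will encode solutions. Even so, we will be able to simulate samples without knowing a solution.

**Lemma 9.** Fix $t\ge1$. A quadratic system can be transformed in polynomial time into $O(d)$ constraints on $d$ bits, each involving at most three bits, with two properties.

1. If the constraints are satisfiable, so is the system.
2. If the system is satisfiable, there is a distribution on satisfying assignments whose marginals on all sets of $t$ bits can be computed in polynomial time from the system alone.

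*Proof.* Write each variable as a sum of $2t+1$ *shares*, $x_a=\sum_jx_{aj}$. For each equation, form a complete graph with vertices $v=(a,j,b,j')$. Give $v$ the charge $\chi_v=c_{ab}x_{aj}x_{bj'}$, and add $c$ to the charge of one fixed vertex. The equation holds exactly when the total charge is zero.

Put a bit $y_e$ on each edge, and require $\chi_v+\sum_{e\ni v}y_e=0$ at each vertex. Express each requirement by three-bit constraints, using new bits for its running sums. Adding the vertex equations cancels the edge bits, which proves property 1.

Given a solution, choose the shares uniformly subject to their sums. Then choose the edge bits uniformly subject to the vertex equations. This is possible because, on a connected graph, the vertex equations are solvable whenever the total charge is zero. The number of solutions is the same for all such charges.

Any $t$ bits are determined by the edges meeting a set $V_0$ of at most $t$ vertices, together with at most $2t$ shares. These shares include those that define the charges on $V_0$. They are independent and uniform, since each variable has $2t+1$ shares.

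Now fix all shares, and take any assignment to the edges meeting $V_0$ that satisfies the equations at $V_0$. In each graph, it leaves a system of total charge zero on the remaining vertices, which form a nonempty complete graph. So all such assignments are equally likely. The marginal can therefore be computed by enumerating at most $2t$ shares and doing linear algebra. $\square$

Suppose the learner runs in time $N=(dk/\varepsilon)^{C_0}$, with $C_0$ a positive integer. Apply Lemma 9 with $t=14C_0$, and write the bits as $\xi\in\{\pm1\}^d$. We may assume that $d$ is large. Set
$$r=d^{-6C_0-2},\qquad\rho=r\sqrt d,\qquad\varepsilon=r^7,\qquad k=d^{2t}.$$

Assume that the system is satisfiable. By Carathéodory's theorem, some distribution on at most $(d+1)^t\le k$ satisfying assignments has the same moments up to degree $t$ as the distribution in Lemma 9. Let $\pi$ be the law of $r\xi$ under it. Then $\pi*\phi$ is a valid input for the learner.

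**Simulating samples.** Let $L=\int L_\mu\,d\pi(\mu)$, the density of $\pi*\phi$ with respect to $\gamma$. Its Hermite truncation $L^{\le t}$ is computable from the known moments, and
$$\|L-L^{\le t}\|_{L^2(\gamma)}\le\Big(\sum_{n>t}\rho^{2n}/n!\Big)^{1/2}\le\rho^t .$$
By convexity,
$$\int(L-2)_+\,d\gamma\le\Pr\big(N(\rho^2/2,\rho^2)>\log2\big)\le e^{-1/(8\rho^2)}\le\rho^t .$$
So clipping $L^{\le t}$ to $[0,2]$ gives a function within $2\rho^t$ of $L$ in $L^1(\gamma)$. Rejection sampling from $\gamma$, carried out to polynomially many bits, simulates one sample with total variation error $O(\rho^t)$. Over $N$ samples the error is $O(N\rho^t)$, and
$$N\rho^t\le\big(d^{3C_0+1/2}\,r^{1/2}\big)^t=d^{-t/2}.$$
Thus, with probability at least $1/2$, the learner outputs a mixing measure $\hat\pi$ with $\|(\hat\pi-\pi)*\phi\|_1\le2\varepsilon$.

**Extracting a solution.** For each constraint $j$, let $W_j$ be the multilinear extension of the indicator that it is violated. Put $y_a=\sin\mu(a)/\sin r$, where $\mu(a)$ is the $a$-th coordinate of $\mu$, and define
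$$V(\mu)=\sum_a(y_a^2-1)^2+\sum_jW_j(y)^2 .$$
Then $V\ge0$, and $V=0$ on the support of $\pi$. Also $V(\mu)=\sum_\zeta b_\zeta e^{i\langle\zeta,\mu\rangle}$, with $|\zeta|\le4$ and $\sum|b_\zeta|=O(dr^{-6})$.

The characteristic functions of $\hat\pi$ and $\pi$ differ at $\zeta$ by at most $2\varepsilon e^{|\zeta|^2/2}$. Hence $\int V\,d\hat\pi=O(dr)=o(1)$.

Some output mean therefore has $V=o(1)$. For that mean, every $y_a$ is within $o(1)$ of $\pm1$ and every $W_j(y)$ is $o(1)$. So $\mathrm{sign}(y)$ satisfies all the constraints.

We run the learner for $N$ steps and check every output mean. An unsatisfiable system is never accepted. Hence $\mathsf{NP}=\mathsf{RP}$. $\square$

## 9. The number of clusters in transfer clustering

We use the multi-cluster model of [CN], with unit noise and one source. The target has $n$ observations with means $\mu_1,\dots,\mu_k$ and independent uniform labels. The source has means $\vartheta_1,\dots,\vartheta_k$ and $n_S/k$ observations per cluster.

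We take the source partition as known. In the regime $d\gg n_S$, [CN] first recover it exactly. We therefore observe $\hat\vartheta_a\sim N(\vartheta_a,(k/n_S)I)$.

For every pair $a\ne b$, the contrasts $\delta_T=\mu_a-\mu_b$ and $\delta_S=\vartheta_a-\vartheta_b$ are assumed to satisfy
$$|\delta_T|\ge\Delta_T,\qquad|\delta_S|\ge\Delta_S,\qquad|\langle\delta_T,\delta_S\rangle|\ge\alpha|\delta_T||\delta_S| .$$
Define the effective separation $\Gamma$ by
$$\Gamma^2=\alpha^2\Delta_T^2\min\Big\{1,\frac{n_S\Delta_S^2}{kd}\Big\}.$$
The transfer guarantee of [CN] requires $\Gamma^2\gg k^6\log k$, with $n\gg k^2$.

**Theorem 10.**

(a) If $\Gamma^2\ge C\log(k/\varepsilon)$ and $n\ge(k/\varepsilon)^C$, a polynomial-time estimator misclusters an expected fraction at most $\varepsilon$ of the target. The required $n$ does not depend on $d$.

(b) Suppose $k\ge C$, $n\ge8k$ and $\alpha^2d\ge C\log k$. If
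$$\Gamma^2+\frac{n\Delta_T^4}{kd}\le c\log k,$$
then every estimator of the $k$ clusters misclusters an expected fraction at least $1/4$ on some instance.

*Proof of (a).* Let $\ell=\log(k/\varepsilon)$ and $v=2k/n_S$. If $d\le C_1\ell$, do not project; the separation is already $\Delta_T\ge\Gamma$. Otherwise, project the target onto the span of the $\hat\vartheta_a$ and a uniformly random subspace of dimension $\lceil C_1\ell\rceil$.

Write $\hat\delta_S=\hat\vartheta_a-\hat\vartheta_b$. By Gaussian concentration and a union bound, the following hold for all pairs with probability $1-\varepsilon/8$:

- $|\hat\delta_S|\le|\delta_S|+2\sqrt{vd}$.
- $|\langle\hat\delta_S-\delta_S,\delta_T\rangle|\le C_2\sqrt{v\ell}\,|\delta_T|$.
- The projection of $\delta_T$ onto the random subspace has length at least $|\delta_T|\sqrt{\ell/d}$.

If $\alpha\Delta_S\ge2C_2\sqrt{v\ell}$, the component of $\delta_T$ along $\hat\delta_S$ has length at least
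$$\frac{\alpha\Delta_T\Delta_S}{2(\Delta_S+2\sqrt{vd})}\ge c\Gamma .$$
Otherwise $\Gamma\le3C_2\Delta_T\sqrt{\ell/d}$, and the random subspace retains length at least $c\Gamma$.

So the projected target is a mixture in dimension $O(k+\ell)$, with Bayes error at most $ke^{-c^2\Gamma^2/8}$. Train the algorithm of Theorem 1 on an $\varepsilon/8$ fraction of the target, with accuracy parameter $\varepsilon/8$. Apply its rule to the rest, and keep the $k$ largest clusters.

*Proof of (b).* Put $\alpha'=\min(1,2\alpha)$ and $\tau=\Delta_T^2/d$. With independent standard Gaussian vectors $g_a,g_a'$, draw
$$\vartheta_a=\Delta_Sg_a/\sqrt d,\qquad\mu_a=\sqrt\tau\,\big(\alpha'g_a+\sqrt{1-\alpha'^2}\,g_a'\big).$$
The squared contrasts concentrate around $2\Delta_S^2$ and $2\Delta_T^2$. Their cosines all lie within $O(\sqrt{\log k/d})$ of $\alpha'$ with high probability, and equal $1$ if $\alpha'=1$. Since $\alpha^2d\ge C\log k$, the instance satisfies the assumptions with probability at least $3/4$.

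Let $\mathcal R_j$ consist of the source and all target points other than the $j$-th, together with their labels. The labels are independent, so
$$I(z;\text{data})\le\sum_jI(z_j;X_j\mid\mathcal R_j)\le\sum_jI(z_j,\mathcal R_j;X_j).$$
Marginally, $X_j\sim N(0,(1+\tau)I)$. Given $(z_j,\mathcal R_j)$, it is Gaussian with covariance $(1+\tau')I$, where $\tau'$ is the posterior variance of one coordinate of $\mu_{z_j}$.

The source reduces this variance from $\tau$ by at most $4\Gamma^2/d$. Each labelled target point from the same cluster reduces it by at most $\tau^2$. Therefore
$$I(z_j,\mathcal R_j;X_j)=\frac d2\,\mathbb E\log\frac{1+\tau}{1+\tau'}\le2\Gamma^2+\frac{n\Delta_T^4}{2kd}\le2c\log k .$$

A fixed labelling agrees with $z$ on at least half the points, after some permutation, with probability at most $k!\,2^nk^{-n/2}\le k^{-n/4}$. By Fano's inequality, an estimator achieves such agreement with probability at most
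$$\frac{2cn\log k+\log2}{(n/4)\log k}\le\frac14$$
when $c$ is small. So with probability at least $1/2$, the instance is valid and more than half the points are misclustered. $\square$
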